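\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bK}{\mathbf K}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
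\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Newforms in the depth aspect]{Quantum unique ergodicity for newforms on $\PGL_n$ in the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum unique ergodicity for newforms of level $p^c$, $c\to\infty$, on compact arithmetic quotients of $\PGL_n$, for every $n$, every prime $p$ and every type of generic local component. The proof lifts a newform to an eigenvector of a large unipotent subgroup, and uses the Hecke operators at one other prime to exclude proper homogeneous limits. As an application, we obtain mass equidistribution on $\SL_n(\BZ)\backslash\SL_n(\BR)$ for cuspidal newforms of level $p^c$ and bounded archimedean type, unconditionally for $n\le4$ and for tempered forms in general.
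\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and let $\bG$ be a $\BQ$-form of $\PGL_n$, inner or outer. Let $Y=\bG(\BQ)\backslash\bG(\BA)$, with its invariant probability measure $dx$. The mass of a unit vector $\phi\in L^2(Y)$ is the measure
\[\mu_\phi=|\phi(x)|^2dx.\]

The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that the masses of eigenfunctions equidistribute as the eigenvalue grows. For $n=2$, Kowalski, Michel and VanderKam \cite{KMV} conjectured the same for newforms of growing level, after pushing the masses forward to level one. For holomorphic forms this was proved by Nelson \cite{Ne11} and Nelson--Pitale--Saha \cite{NPS}, see also \cite{Hu}. In the depth aspect, where the level is a growing power of a fixed prime, the results extend to Maass forms and to quaternion algebras, see \cite[\S1.10]{NPS} and \cite{Ne18}. These works use the triple product formula or the uniqueness of trilinear forms on $\GL_2$, and neither is available for $n\ge3$. In higher rank, Silberman and Venkatesh \cite{SV} treat growing spectral parameters at a fixed level, while for growing level there are statements on average, such as \cite{BMMP}. We know of no earlier equidistribution theorem for individual newforms of growing level on $\PGL_n$ with $n\ge3$.

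\subsection{The main results}
Fix distinct primes $p,\ell$ at which $\bG$ splits, and identify $\bG$ with $\PGL_n$ over $\BQ_p$ and $\BQ_\ell$. Let $K_0(p^c)\subseteq\GL_n(\BZ_p)$ consist of the matrices with last row congruent to $(0,\dots,0,*)$ modulo $p^c$. We call a unit vector $\phi\in L^2(Y)$ a \emph{newvector of exponent $c$} if
\begin{itemize}
\item its $\bG(\BQ_p)$-translates span an irreducible generic representation of conductor $p^c$, and $\phi$ is fixed by $K_0(p^c)$;
\item it is fixed by $\GL_n(\BZ_\ell)$ and is an eigenvector of the Hecke operators at $\ell$.
\end{itemize}
Nothing is assumed at the other places. Let $\bG(\BA)^+$ be the image of the adelic points of the simply connected cover of $\bG$.

\begin{theorem}\label{intro-main}
Let $\phi_i$ be newvectors of exponents $c_i\to\infty$. Then every weak-$*$ limit of the measures $\mu_{\phi_i}$ is invariant under $\bG(\BA)^+$.
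\end{theorem}

The theorem includes supercuspidal components at $p$, and primes $p$ dividing $n$. If $\bG$ is anisotropic, for instance a definite unitary group, then $Y$ is compact and the limits are probability measures. For division algebras we get the following statement.

\begin{corollary}\label{intro-div}
Let $D$ be a central division algebra of degree $n$ over $\BQ$, split at $\infty$, $p$ and $\ell$, and let $\CO_D$ be a maximal order. Let $\phi_i$ be normalized newforms on $\PGL_1(D)$, generic at $p$, of levels $N_i$ with $\ell\nmid N_i$ and $v_p(N_i)\to\infty$. Then the images of $\mu_{\phi_i}$ on $\CO_D^\times\backslash\PGL_n(\BR)$ converge to the invariant probability measure.
\end{corollary}

In contrast with \cite{SV}, the degree need not be prime and the archimedean parameters are arbitrary.

For the split group one must also control the cusps. We say that a sequence of cusp forms has \emph{bounded archimedean type} if their infinitesimal characters are bounded and they lie in a fixed finite set of $\mathrm O(n)$-types.

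\begin{theorem}\label{intro-split}
Let $\phi_i$ be normalized cuspidal newforms on $\PGL_n$ of levels $p^{c_i}\to\infty$. Every weak-$*$ limit of the images of $\mu_{\phi_i}$ on $\SL_n(\BZ)\backslash\SL_n(\BR)$ is a multiple of the invariant probability measure. The multiple is $1$ if the sequence has bounded archimedean type and either
\begin{enumerate}
\item $n\le4$, or
\item the $\phi_i$ are tempered at all primes other than $p$.
\end{enumerate}
\end{theorem}

Condition (2) is predicted by the Ramanujan conjecture, and is known for self-dual cohomological forms \cite{Cl}. We do not exclude escape of mass for non-tempered forms when $n\ge5$. Our method gives no rate of convergence, and says nothing about squarefree levels.

\subsection{The strategy and organization}
We follow the general plan of Lindenstrauss \cite{Li}, which combines a lift of the mass, measure rigidity and Hecke operators. Two inputs are needed.

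The first is a lift which is invariant under a unipotent group, so that Ratner's theorem applies. Like the $p$-adic microlocal lifts of \cite{Ne18}, which give diagonal invariance for principal series of $\GL_2$, it is singled out by a character of a compact open subgroup. An archimedean counterpart is the horocycle invariance of vectors of large weight, see \cite{Ze} and \cite{Re}.

The second input is that limits of Hecke eigenfunctions give no mass to the orbits of proper subgroups. Results of this kind go back to \cite{RS}, see also \cite{SS} and \cite{dFS}, and the use of a single prime appears in \cite{BL}. Here the subgroups can be as large as $\Sp_n$ or a maximal parabolic. We exclude them by showing that representations induced from them have no spherical discrete spectrum.

In \S\ref{sec:pre} we recall facts on Hecke operators. The lift is constructed in \S\ref{sec:lift}. The local vanishing results are proved in \S\ref{sec:vanish} and applied to limit measures in \S\ref{sec:locus}. In \S\ref{sec:equi} we prove Theorem \ref{intro-main} and Corollary \ref{intro-div}. In \S\ref{sec:cusp} we treat the cusps and prove Theorem \ref{intro-split}.

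\section{Preliminaries}\label{sec:pre}
Put $\CO=\BZ_\ell$, $G=G_n=\GL_n(\BQ_\ell)$ and $K=K_n=\GL_n(\CO)$. Compact groups have volume one when we average over them, and $\vol K=1$. Groups act on functions by right translation unless stated otherwise. For $0<k<n$ let $Q_k=(G_k\times G_{n-k})U_k$ be the upper triangular maximal parabolic subgroup, with unipotent radical $U_k$.

\subsection{Hecke eigenvectors}
Let $\CH_n$ be the spherical Hecke algebra of $G$. An \emph{eigenvector} in a unitary representation of $G$ is a nonzero $K$-fixed eigenvector of $\CH_n$. It generates an irreducible subrepresentation. A character of $\CH_n$ is given by its Satake parameter $\alpha=\{\alpha_1,\dots,\alpha_n\}$. If the character respects adjoints, as it does for an eigenvector, then
\begin{equation}\label{sym}
\{\alpha_1,\dots,\alpha_n\}=\{\bar\alpha_1^{-1},\dots,\bar\alpha_n^{-1}\}\quad\text{as multisets.}
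\end{equation}

Let $\CP_n(X)\in\CH_n[X]$ have Satake transform $P_\alpha(X)=\prod_i(1-\alpha_iX)$, and let $\Delta_{n,j}=\{g\in M_n(\CO);\ v_\ell(\det g)=j\}$. By \cite[Chapter V]{Mac} we have
\begin{equation}\label{tamagawa}
\CP_n(X)^{-1}=\sum_{j\ge0}\ell^{-j(n-1)/2}1_{\Delta_{n,j}}X^j,\qquad \vol\Delta_{n,j}\ll\ell^{j(n-1)}.
\end{equation}

Let $I_k\subseteq K$ be the preimage of $Q_k(\mathbb F_\ell)$ and $z_k=\diag(\ell1_k,1_{n-k})$. The double coset $I_kz_kI_k$ defines an operator $\CU_k$ on $I_k$-fixed vectors, which we normalize so that
\[\CU_k^j=\ell^{jk(n-k)/2}\int_{U_k(\CO)}uz_k^j\,du,\qquad j\ge0.\]
The next lemma follows from the identification of Iwahori-fixed vectors with the Jacquet module \cite[\S2]{Cas}.

\begin{lemma}\label{U-op}
Let $\pi$ be generated by an eigenvector with parameter $\alpha$. Then $\dim\pi^{I_k}\le n!$, and each eigenvalue of $\CU_k$ on $\pi^{I_k}$ is a product of $k$ of the $\alpha_i$.
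\end{lemma}

\subsection{Induced representations}
All inductions are unitary. We use induction in stages and the following two facts freely. If $L'\subseteq L$ is closed of finite index, then $\Ind_L^G\rho$ embeds in $\Ind_{L'}^G\rho$. If $U\subseteq L\subseteq R$ are closed subgroups with $U$ normal in $R$, and $\rho^U=0$, then $(\Ind_L^R\rho)^U=0$.

\begin{lemma}\label{Levi}
Let $Q=MU$ be a standard parabolic subgroup and $\tau$ a unitary representation of $M$. If $\Ind_Q^G\tau$ has an eigenvector, then $\tau^{K\cap M}$ contains an eigenvector of the spherical Hecke algebra $\CH_M$.
\end{lemma}
\begin{proof}
We have $(\Ind_Q^G\tau)^K=\tau^{K\cap M}$, on which $\CH_n$ acts through the Satake map $\CH_n\to\CH_M$. This is a finite map of commutative algebras. So the given eigenvector generates a finite-dimensional $\CH_M$-module.
\end{proof}

\section{Reduction to unipotent invariant measures}\label{sec:lift}
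Let $\phi$ be a newvector of exponent $c\ge3$, and let $\pi$ be the span of its $\bG(\BQ_p)$-translates. By \cite{JPSS},
\begin{equation}\label{new}
\pi^{K_0(p^c)}=\mathbb C\phi,\qquad\pi^{K_0(p^{c-1})}=0.
\end{equation}
Put $m=\lfloor c/3\rfloor$. Fix a character $\psi$ of $\BQ_p$ with kernel $\BZ_p$. We write matrices in blocks of sizes $n-1$ and $1$:
\[g=\begin{pmatrix}A&b\\y&d\end{pmatrix},\qquad \bar u(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad u(t)=\begin{pmatrix}1&te_1\\0&1\end{pmatrix}.\]

\subsection{The subgroup $J$}
Let $\bar U=\{\bar u(y);\ y\in p^{c-m}\BZ_p^{n-1}\}$. For a column vector $\eta\in(\BZ/p^m)^{n-1}$ set
\[\phi_\eta=\int_{\bar U}\psi(-p^{-c}y\eta)\,\bar u(y)\phi\,dy.\]
Then $\phi=\sum_\eta\phi_\eta$ is the decomposition of $\phi$ under $\bar U$. We call $\eta$ primitive if $\eta\not\equiv0\bmod p$.

\begin{lemma}\label{freq}
For $g\in K_0(p^{c-m})$ we have $g\phi_\eta=\psi(p^{-c}y\eta/d)\,\phi_{A\eta/d}$. Moreover, $\phi_\eta\ne0$ if and only if $\eta$ is primitive.
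\end{lemma}
\begin{proof}
For $\bar u(y')\in\bar U$ we have $g\bar u(y')\in\bar u(y'')K_0(p^c)$, where
\[y''=(y+dy')(A+by')^{-1}\equiv(y+dy')A^{-1}\bmod p^c\]
because $2(c-m)\ge c$. The formula follows by changing variables. Next, $\sum_{\eta\equiv0\bmod p}\phi_\eta$ is the average of $\phi$ over $\bar u(p^{c-1}\BZ_p^{n-1})$. This equals its average over $K_0(p^{c-1})$, which is zero by \eqref{new}. The summands are orthogonal, so they all vanish. The remaining $\phi_\eta$ are permuted transitively by $\GL_{n-1}(\BZ_p)$, so none of them vanishes.
\end{proof}

The map $g\mapsto A/d\bmod p^m$ is a homomorphism on $K_0(p^{c-m})$. Hence
\[J=\{g\in K_0(p^{c-m});\ Ae_1\equiv de_1\bmod p^m\}\]
is a subgroup. By Lemma \ref{freq} it acts on $\phi_{e_1}$ by the character $\theta(g)=\psi(p^{-c}y_1/d)$.

\begin{lemma}\label{line}
The $\theta$-eigenspace of $J$ in $\pi$ is $\mathbb C\phi_{e_1}$.
\end{lemma}
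\begin{proof}
Let $w$ lie in the eigenspace. It is fixed by $J\cap K_0(p^c)$. The cosets of this group in $K_0(p^c)$ are represented by matrices $\kappa_\eta=\diag(A_\eta,1)$ with $A_\eta e_1\equiv\eta$ primitive and $\kappa_{e_1}=1$. By \eqref{new}, $\sum_\eta\kappa_\eta w$ is a multiple of $\phi$. Since $\bar U$ acts on $\kappa_\eta w$ by $\psi(p^{-c}y\eta)$, we conclude by comparing $e_1$-components.
\end{proof}

\subsection{The lift $\phi^\flat$}
Put $\phi^\flat=\phi_{e_1}/\|\phi_{e_1}\|$. It is again an eigenvector at $\ell$.

\begin{proposition}\label{lift}
The measure $\mu_{\phi^\flat}$ is invariant under $u(p^{-m}\BZ_p)$, and
\begin{equation}\label{average}
\int_{\bar U}\mu_{\bar u\phi}\,d\bar u=\int_{\GL_{n-1}(\BZ_p)}\mu_{\kappa\phi^\flat}\,d\kappa.
\end{equation}
\end{proposition}
\begin{proof}
For $g\in J$ and $t\in p^{-m}\BZ_p$ we have
\[u(t)gu(-t)=\begin{pmatrix}A+te_1y&b+t(de_1-Ae_1)-t^2y_1e_1\\y&d-ty_1\end{pmatrix}.\]
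Since $c\ge3m$, the upper right block is integral and the diagonal blocks are unchanged modulo $p^m$. So $u(t)$ normalizes $J$ and preserves $\theta$. By Lemma \ref{line} it acts on $\phi^\flat$ by a scalar of absolute value one, which gives the invariance. Both sides of \eqref{average} have density $\sum_\eta|\phi_\eta|^2$, by Parseval's identity and Lemma \ref{freq} respectively.
\end{proof}

\section{Vanishing results on Hecke eigenvectors}\label{sec:vanish}

\subsection{Parabolic subgroups}
\begin{proposition}\label{parabolic}
Let $\rho$ be a unitary representation of $Q_k$ with $\rho^{U_k}=0$. Then $\Ind_{Q_k}^G\rho$ has no eigenvector.
\end{proposition}
\begin{proof}
Using the outer automorphism of $G$, we may assume $k\le n-k$. We argue by induction on $n$, and then on $k$. Identify $U_k$ with the $k\times(n-k)$ matrices $y$. Its characters are $y\mapsto\psi_\ell(\tr By)$, where $\psi_\ell$ has kernel $\CO$ and $B\in\Hom(\BQ_\ell^k,\BQ_\ell^{n-k})$. The $Q_k$-orbits of characters are classified by the rank of $B$. Passing to a direct summand, we may assume that the spectral measure of $\rho|_{U_k}$ is carried by one orbit, of rank $r\ge1$.

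Case (1): $r<k$. Choose $B$ in the orbit with kernel $\BQ_\ell^{k-r}$. Its stabilizer lies in $R=Q_k\cap Q_{k-r}$. By Mackey's theorem, $\rho=\Ind_R^{Q_k}\rho'$ with $(\rho')^{U_k}=0$. The group $U_{k-r}$ is normal in $R$. Write $\rho'=\rho_1\oplus\rho_2$ with $\rho_1=(\rho')^{U_{k-r}}$.

As $\Ind_R^{Q_{k-r}}\rho_2$ has no $U_{k-r}$-fixed vector, $\Ind_R^G\rho_2$ has no eigenvector by induction on $k$. On the other hand, $\rho_1$ is a representation of $R/U_{k-r}=G_{k-r}\times Q'$, where $Q'\subset G_{n-k+r}$ is parabolic of type $(r,n-k)$. The unipotent radical of $Q'$ is the image of $U_k$, so it has no fixed vector in $\rho_1$. By Lemma \ref{Levi}, an eigenvector in $\Ind_R^G\rho_1$ would give one in $\Ind_{Q'}^{G_{n-k+r}}\rho_1$. This is impossible by induction on $n$.

Case (2): $r=k$. Suppose $f$ is an eigenvector with parameter $\alpha$. Then $w=f(1)$ is nonzero and fixed by $K\cap Q_k$. The cosets $gK$ of integral matrices are represented by
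\[\begin{pmatrix}1&0\\0&b\end{pmatrix}\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}a&0\\0&1\end{pmatrix},\]
where $a$ and $b$ are integral and taken modulo $K_k$ and $K_{n-k}$, and $y$ is integral and taken modulo $aM_{k\times(n-k)}(\CO)$. There are $|\det a|^{k-n}$ choices of $y$, and the modulus character takes the value $|\det a|^{n-k}|\det b|^{-k}$. Let $e$ be the projection onto $\rho^{U_k(\CO)}$. Evaluating $\CP_n(X)^{-1}f$ at $1$ by \eqref{tamagawa}, we get
\[P_\alpha(X)^{-1}w=\CP_{n-k}(X)^{-1}\,e\,\CP_k(X)^{-1}w,\]
where $\CH_k$ and $\CH_{n-k}$ act through the restrictions of $\rho$ to the two diagonal blocks. In other words,
\begin{equation}\label{factor}
\frac{\CP_{n-k}(X)w}{P_\alpha(X)}=\sum_{j\ge0}ew_jX^j,\qquad w_j=\ell^{-j(k-1)/2}\int_{\Delta_{k,j}}\rho(a)w\,da.
\end{equation}

Let $\mathcal B$ be the set of integral $B$ of rank $k$ modulo $\ell$. The sets $\mathcal Bh$ for $h\in K_k\backslash G_k$ partition the matrices of rank $k$. Let $E_h$ be the corresponding spectral projections. They commute with $e$ and satisfy $E_h\rho(a)=\rho(a)E_{ha}$. By the Cauchy--Schwarz inequality and the volume bound in \eqref{tamagawa},
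\[\sum_j\|E_hw_j\|^2\ll\sum_j\int_{\Delta_{k,j}}\|E_{ha}w\|^2da\le\|w\|^2.\]
So, after applying any $E_h$, the rational function \eqref{factor} has no pole in $|X|\le1$. Hence $P^+(X)=\prod_{|\alpha_i|\ge1}(1-\alpha_iX)$ divides $\CP_{n-k}(X)w$.

The coefficients of the remainder of $\CP_{n-k}(X)$ modulo $P^+(X)$ thus annihilate $w$. They generate a proper ideal in the commutative $C^*$-algebra generated by $\CH_{n-k}$ on $\rho^{K_{n-k}}$, so some character of this algebra kills them. Its Satake parameter $\beta$ contains all $\alpha_i$ with $|\alpha_i|\ge1$, with multiplicities. By \eqref{sym} for $\alpha$ and $\beta$, it contains all of $\alpha$. But $\beta$ has only $n-k$ entries, a contradiction.
\end{proof}

\begin{corollary}\label{modulus}
Let $Q=MU$ be a proper parabolic subgroup and $L$ the kernel of its modulus character $\delta_Q$. Then $\Ind_L^G\rho$ has no eigenvector, for any unitary $\rho$.
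\end{corollary}
\begin{proof}
We may assume $Q$ is standard. Put $\tau=\Ind_L^Q\rho$. By Proposition \ref{parabolic}, an eigenvector of $\Ind_Q^G\tau$ lies in $\Ind_Q^G\tau^{U_k}$ for each $Q_k\supseteq Q$, hence in $\Ind_Q^G\tau^U$. By Lemma \ref{Levi}, the center of $M$ then has an eigenline in $\tau$. But $\tau$ is a Hilbert sum indexed by $Q/L\cong\BZ$, and a central element $z$ with $\delta_Q(z)\neq1$ shifts the summands. So $z$ has no eigenline.
\end{proof}

\subsection{Reductive subgroups}
Let $\bar G=\PGL_n(\BQ_\ell)$. In this subsection $L\subset\bar G$ and the unitary representation $\rho$ of $L$ are of one of two kinds:
\begin{enumerate}
\item[(i)] $L$ is the image of $\GL_{n/d}(E)$, where $E/\BQ_\ell$ is a field extension of degree $d\ge2$;
\item[(ii)] $L$ is the image of $\Sp_n(\BQ_\ell)$ with $n\ge4$, and $\rho^L=0$.
\end{enumerate}
Suppose $f\in\Ind_L^{\bar G}\rho$ is an eigenvector with parameter $\alpha$. Choose $g$ with $w=f(g)\ne0$. For a real function $F\in C_c^\infty(\bar G)$ define $\xi_F\in\Ind_L^{\bar G}\rho$ by $\xi_F(x)=\int_LF(l^{-1}x)\rho(l)w\,dl$. By unfolding, for any smooth vector $f'$ we have
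\begin{equation}\label{unfold}
\<f',\xi_F\>=\int_{\bar G}F(x)\<f'(x),w\>dx,\qquad\|\xi_F\|^2=\int_L\<lF,F\>\<\rho(l)w,w\>dl,
\end{equation}
where $lF$ denotes the left translate. For $x\in G$, let $s_1\ge\dots\ge s_n$ be the absolute values of its elementary divisors, and put $\sigma(x)=\log_\ell(s_1/s_n)$.

\begin{lemma}\label{tempered}
We have $|\alpha_i|=1$ for all $i$.
\end{lemma}
\begin{proof}
For $j\ge1$ let $T_j$ be the spherical Hecke function on $\bar G$ with Satake transform $\sum_i\alpha_i^j$. It is real and supported on $\sigma\le j$. By the spherical Plancherel formula, $|\<xT_j,T_j\>|\le n^2\,\Xi(x)$, where $\Xi$ is Harish-Chandra's function. Taking $F=gT_j$ in \eqref{unfold}, we obtain
\begin{equation}\label{growth}
\Big|\sum_i\alpha_i^j\Big|^2\ll\int_{l\in L,\ \sigma(l)\le2j+O(1)}\Xi(l)\,|\<\rho(l)w,w\>|\,dl.
\end{equation}
We estimate the integral by the Cartan decomposition of $L$, writing $\lesssim$ for a bound up to a polynomial in $\sigma$. Recall that $\Xi\lesssim\prod_{a<b}(s_a/s_b)^{-1/2}$.

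In case (i), extend $|\cdot|$ to $E$ and let $l=\diag(t_a)$ with $|t_1|\ge|t_2|\ge\cdots$. Its double coset has volume $\ll\prod_{a<b}|t_a/t_b|^d$, while $\Xi(l)\lesssim\prod_{a<b}|t_a/t_b|^{-d^2/2}$. Note that $d^2/2\ge d$.

In case (ii), let $l=\diag(t_1,\dots,t_{n/2},t_{n/2}^{-1},\dots,t_1^{-1})$ with $|t_1|\ge\dots\ge|t_{n/2}|\ge1$. The volume is $\ll\prod_a|t_a|^{n+2-2a}$, and $\Xi(l)\lesssim\prod_a|t_a|^{-(n+1-2a)}$. As $w$ is smooth and $\rho^L=0$, the bound of Howe and Oh \cite[Theorem 1.1]{Oh}, applied to the long roots, shows that the matrix coefficient is $\lesssim\prod_a|t_a|^{-1}$ on the double coset.

In both cases each double coset contributes $\lesssim1$, so \eqref{growth} is bounded by a polynomial in $j$. Thus $\sum_i(1-\alpha_iX)^{-1}$ is holomorphic for $|X|<1$, and $|\alpha_i|\le1$. We conclude by \eqref{sym}.
\end{proof}

Put $k=n-1$ in case (i) and $k=n-2$ in case (ii), and write $z=z_k$, $I=I_k$. Lift $g$ to $G$. Let $\Lambda=g\CO^n$ and let $P_0\subset\Lambda$ be spanned by the last $n-k$ columns of $g$. In case (ii) we scale the symplectic form $\omega$ and move $g$ within $gK$ so that $\omega(P_0,P_0)=\omega(\Lambda,\Lambda)=\CO$. Set $\Omega_j=gzIz^jI\subset\bar G$ for $j\ge0$.

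\begin{lemma}\label{ray}
The sets $\{l\in L;\ l\Omega_j\cap\Omega_j\ne\emptyset\}$ lie in a compact set independent of $j$. The images of $\Omega_j$ in $L\backslash\bar G$ eventually avoid every compact set.
\end{lemma}
\begin{proof}
Put $i=j+1$. For $x\in\Omega_j$, the lattice $x\CO^n$ is homothetic to
\[\Lambda_P=\Lambda+\ell^{-i}P,\]
where $P$ is a direct summand of $\Lambda$ congruent to $P_0$ modulo $\ell\Lambda$. If $l\Omega_j$ meets $\Omega_j$, then a lift of $l$ satisfies $l\Lambda_P=\Lambda_{P'}$ for two such summands. In case (ii) the lift can be taken in $\Sp_n$, because the two lattices have the same volume.

In case (i), the ratio $s_1/s_2$ is bounded on $CLC$ for each compact $C$, since $d\ge2$. The lattices $\Lambda$ and $l\Lambda$ have cyclic quotients of the same order in $\Lambda_{P'}$. So $g^{-1}lg$ has elementary divisors $(\ell^{-a},1,\dots,1,\ell^a)$, and $a$ is bounded. For $x\in\Omega_j$, the element $g^{-1}x$ has $s_1/s_2=\ell^i$, which gives the second assertion.

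In case (ii), $\omega$ is unimodular on $P$. Hence $\Lambda=P\oplus P^\perp$ and $\Lambda_P=\ell^{-i}P\oplus P^\perp$. It follows that
\[\Lambda=\{y\in\Lambda_P;\ \omega(y,\Lambda_P)\subseteq\ell^{-i}\CO\},\]
so $l\Lambda=\Lambda$. Since $P^\perp\ne0$, the valuations of two elementary divisors of $\omega$ on $\Lambda_P$ differ by at least $2i$. This gives the second assertion.
\end{proof}

\begin{proposition}\label{reductive}
In cases \emph{(i)} and \emph{(ii)}, $\Ind_L^{\bar G}\rho$ has no eigenvector.
\end{proposition}
\begin{proof}
Let $F_j=\vol(I)^{-1}\ell^{-jk(n-k)/2}1_{\Omega_j}$. Its $L^2$-norm is independent of $j$. By \eqref{unfold} and Lemma \ref{ray}, the vectors $\xi_{F_j}$ are bounded and tend weakly to zero. Since $zIz^{-1}\subseteq K$, the vector $f'=z^{-1}f$ is fixed by $I$. Therefore
\[\<(\CU_k^jf')(gz),w\>=\<f',\xi_{F_j}\>\longrightarrow0.\]
By Lemmas \ref{U-op} and \ref{tempered}, this sequence satisfies a linear recurrence whose characteristic roots have absolute value one. So it vanishes identically. But its term for $j=0$ is $\|w\|^2\ne0$.
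\end{proof}

We can now state the result of this section.

\begin{theorem}\label{local}
Let $L\subset\bar G$ be the image of one of the following groups:
\begin{enumerate}
\item[(a)] the kernel of the modulus character of a proper parabolic subgroup;
\item[(b)] the normalizer of a commutative semisimple unital subalgebra $E\neq\BQ_\ell$ of $M_n(\BQ_\ell)$;
\item[(c)] $\GSp_n(\BQ_\ell)$ with $n\ge4$.
\end{enumerate}
Then $\Ind_L^{\bar G}\rho$ has no eigenvector, for any unitary representation $\rho$ of $L$.
\end{theorem}
\begin{proof}
Case (a) is Corollary \ref{modulus}. In case (b) we pass to the centralizer of $E$, which has finite index. If $E$ is a field, Proposition \ref{reductive} applies. Otherwise the centralizer lies, up to conjugacy, in some $G_k\times G_{n-k}$. A representation of $Q_k$ induced from this subgroup restricts on $U_k$ to a multiple of $L^2(U_k)$, so Proposition \ref{parabolic} applies.

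In case (c) we replace $L$ by the image of $\Sp_n$. By Proposition \ref{reductive} it remains to treat the trivial representation $\rho$. Hironaka and Sato \cite{HS} identify $L^2(\Sp_n\backslash G)^K$ with the symmetric $L^2$-functions on the torus $|x_1|=\dots=|x_{n/2}|=1$, for an absolutely continuous measure. Under this identification $\CH_n$ acts by evaluation at the parameter $\{\ell^{\pm1/2}x_a\}$. So the operator $T$ with Satake transform $(\sum\alpha_i)(\sum\alpha_i^{-1})$ acts by a positive multiple of $|\sum x_a|^2$, and has no eigenline as $n\ge4$. But $T$ preserves the level sets of $|\det|$. An eigenvector in $L^2(L\backslash\bar G)$, pulled back to $G$ and restricted to a suitable level set, would span such a line.
\end{proof}

\section{Reduction to the locus $Y_{\bG}$}\label{sec:locus}
For $g\in\bG(\BA)$ let $\bH(g)$ be the smallest $\BQ$-subgroup of $\bG$ whose $\BQ_p$-points contain $g_pu(\BQ_p)g_p^{-1}$. It is connected, and $\bH(\gamma g)=\gamma\bH(g)\gamma^{-1}$ for $\gamma\in\bG(\BQ)$. For a $\BQ$-subgroup $\bH$ with normalizer $\mathbf N$, put
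\[Y_{\bH}=\mathbf N(\BQ)\backslash\{g\in\bG(\BA);\ \bH(g)=\bH\}\subseteq Y.\]
There are countably many $\BQ$-subgroups. Hence these are Borel sets, countable in number, which cover $Y$. They are invariant under $u(\BQ_p)$ and under the adelic points away from $p$.

\begin{lemma}\label{map}
If $\bH\ne\bG$ and $Y_{\bH}\ne\emptyset$, there is a $\bar G$-equivariant Borel map $\Phi:Y_{\bH}\to L\backslash\bar G$ with $L$ as in Theorem \ref{local}.
\end{lemma}
\begin{proof}
Case (1): $\bH$ is not reductive. By Borel--Tits \cite{BT}, the normalizer of its unipotent radical lies in a proper parabolic $\BQ$-subgroup $\bP$. In particular $\mathbf N\subseteq\bP$. Write the modulus character of $\bP(\BA)$ as $\delta_\ell\delta^\ell$, separating the place $\ell$ from the others. It is trivial on $\bP(\BQ)$. By the Iwasawa decomposition there is a continuous $h:\bG(\BA^\ell)\to\BR_{>0}$ with $h(qg)=\delta^\ell(q)h(g)$ for $q\in\bP(\BA^\ell)$. Let $L=\ker\delta_\ell$, and let $t>1$ generate the image of $\delta_\ell$. Given $g$, choose $q\in\bP(\BQ_\ell)$ with
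\[\delta_\ell(q)\le h(g^\ell)<t\,\delta_\ell(q),\]
and put $\Phi(g)=Lqg_\ell$. If $g$ is replaced by $\gamma g$ with $\gamma\in\bP(\BQ)$, we can replace $q$ by $q\gamma^{-1}$. So $\Phi$ descends to $Y_{\bH}$.

Case (2): $\bH$ is reductive. It suffices to find $L\supseteq\mathbf N(\BQ_\ell)$ and put $\Phi(g)=Lg_\ell$. The Lie algebra $\mathfrak h\subset\mathfrak{sl}_n(\BQ_\ell)$ of $\bH$ acts semisimply on $\BQ_\ell^n$. The Lie algebra of $\bH$ meets the minimal nilpotent orbit over $\BQ_p$, hence over every algebraically closed field of characteristic zero. So $\mathfrak h\otimes\overline\BQ_\ell$ contains a nilpotent matrix of rank one.

Let $\mathcal A\subseteq M_n(\BQ_\ell)$ be the unital algebra generated by $\mathfrak h$. It is semisimple and normalized by $\mathbf N(\BQ_\ell)$. If its center is larger than $\BQ_\ell$, we are in case (b). Otherwise $\mathcal A\otimes\overline\BQ_\ell$ is simple and contains a matrix of rank one, so $\mathfrak h$ is absolutely irreducible. An irreducible subalgebra of $\mathfrak{sl}_n$ normalized by a transvection is $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$ \cite[Theorem 1.4]{Ka}. As $\bH\ne\bG$, we get $\mathfrak{sp}_n$ with $n\ge4$. The line of $\mathfrak h$-invariant forms is defined over $\BQ_\ell$ and is stable under $\mathbf N(\BQ_\ell)$, so we are in case (c).
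\end{proof}

\begin{proposition}\label{generic}
Let $\varphi_i\in L^2(Y)$ be unit vectors which are eigenvectors at $\ell$, and suppose $\mu_{\varphi_i}\to\nu$. Then $\nu$ is concentrated on $Y_{\bG}$.
\end{proposition}
\begin{proof}
The algebra $C_0(Y)$ and the abstract group $\bar G$ act covariantly on a Hilbert space ultrapower of $L^2(Y)$. As each Hecke operator is bounded, the vector $\varphi=(\varphi_i)$ is $K$-fixed and an eigenvector of $\CH_n$. Let $\CV$ be the closed span of the vectors $F\cdot g\varphi$ with $F\in C_c(Y)$ and $g\in\bar G$. It is separable and stable under both actions. The action of $C_0(Y)$ on $\CV$ is nondegenerate, and that of $\bar G$ is continuous because each $F$ is uniformly continuous. So $\CV$ carries a $\bar G$-covariant projection-valued measure $\mathsf P$ on $Y$.

Let $\varphi_0$ be the projection of $\varphi$ to $\CV$. For $F\in C_c(Y)$ we have $F\varphi_0=F\varphi$, so $\<F\varphi_0,\varphi_0\>=\nu(F)$. Suppose $\nu(Y_{\bH})>0$ for some $\bH\ne\bG$. Then $\mathsf P(Y_{\bH})\varphi_0$ is nonzero, and hence is an eigenvector in the representation $\mathsf P(Y_{\bH})\CV$. By Lemma \ref{map}, this representation has a system of imprimitivity $\Phi_*\mathsf P$ based on $L\backslash\bar G$. By Mackey's imprimitivity theorem it is induced from $L$, contradicting Theorem \ref{local}.
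\end{proof}

\section{The equidistribution theorem}\label{sec:equi}
We use the measure classification of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT} in the following arithmetic form.

\begin{theorem}[{\cite[Theorem 2]{To}}]\label{ratner}
Let $\Gamma\subset\bG(\BQ)$ be an $\{\infty,p\}$-arithmetic subgroup. Every $u(\BQ_p)$-invariant ergodic probability measure on $\Gamma\backslash(\bG(\BR)\times\bG(\BQ_p))$ is the $g^{-1}H'g$-invariant measure on a closed orbit $\Gamma H'g$. Here $H'$ contains $gu(\BQ_p)g^{-1}$ and has finite index in $\bH(\BR)\times\bH(\BQ_p)$ for a $\BQ$-subgroup $\bH$.
\end{theorem}

\begin{lemma}\label{rigid}
A finite $u(\BQ_p)$-invariant measure $\nu$ on $Y$ which is concentrated on $Y_{\bG}$ is invariant under $\bG(\BA)^+$.
\end{lemma}
\begin{proof}
Let $K^p$ be a compact open subgroup of the finite adelic points away from $p$. Then $Y/K^p$ is a finite union of spaces as in Theorem \ref{ratner}. An orbit $\Gamma H'g$ with $\bH\ne\bG$ misses the image of $Y_{\bG}$. So almost every ergodic component of the image of $\nu$ has $\bH=\bG$. Such a component is invariant under the image $G_p^+$ of $\SL_n(\BQ_p)$, which has no proper subgroup of finite index. Since $K^p$ is arbitrary, $\nu$ is $G_p^+$-invariant.

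Lift $\nu$ to a left $\bG(\BQ)$-invariant Radon measure on $\bG(\BA)$. For a closed normal subgroup of a unimodular group, left and right invariance of a Radon measure are equivalent. Hence the lift is left invariant under the closure of $\bG(\BQ)G_p^+$. By strong approximation this closure contains the closed normal subgroup $\bG(\BA)^+$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-main}]
Pass to a subsequence along which $\mu_{\phi_i}\to\mu$ and $\mu_{\phi_i^\flat}\to\nu$. By Proposition \ref{lift}, Proposition \ref{generic} and Lemma \ref{rigid}, $\nu$ is invariant under $\bG(\BA)^+$. The groups $\bar U$ shrink to the identity as $c_i\to\infty$. So \eqref{average} shows that $\mu$ is an average of translates of $\nu$. As $\bG(\BA)^+$ is normal, it preserves $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-div}]
Let $K_f$ be the image of $\widehat\CO_D^\times$ in $\bG(\BA)$. Taking reduced norms and using $\BA^\times=\BQ^\times\BR_{>0}\widehat\BZ^\times$, we see that $\bG(\BA)^+K_f$ acts transitively on $Y$. By strong approximation, $Y/K_f=\CO_D^\times\backslash\PGL_n(\BR)$. By Theorem \ref{intro-main}, the $K_f$-average of any limit is a multiple of $dx$. The multiple is $1$ because $Y$ is compact.
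\end{proof}

\section{Vanishing of the mass at infinity}\label{sec:cusp}
Let $\bG=\PGL_n$, and let $\bK$ be its standard maximal compact adelic subgroup. Let $\phi$ run through a sequence of cuspidal newforms of levels $p^c\to\infty$ and bounded archimedean type, satisfying (1) or (2) in Theorem \ref{intro-split}. From now on $\ell\ne p$ is a varying prime.

For a rational subspace $W$ of row vectors of dimension $0<k<n$, with $\wedge^kW=\BQ w$, put
\[d(W,g)=|\det g|_{\BA}^{-k/n}\prod_v\|wg_v\|_v,\qquad\lambda(g)=\min_Wd(W,g).\]
The norms are Euclidean at $\infty$ and maximum norms elsewhere. Then $\lambda$ is a $\bK$-invariant function on $Y$, and the sets $\{\lambda\ge\varepsilon\}$ are compact.

\subsection{The high part of the cusp}
Let $M_\ell$ be the largest absolute value of a Satake parameter of $\phi$ at $\ell$. For fixed $\gamma,\varepsilon>0$ we have
\begin{equation}\label{ramanujan}
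M_\ell\ll p^{\varepsilon c}\quad\text{for at least half of the primes }\ell\le p^{\gamma c}.
\end{equation}
This is clear under (2). Under (1) it follows from Brumley's bound \cite{Br}
\[\sum_\ell M_\ell^2\,\ell^{-1-\varepsilon}\ll_\varepsilon C(\phi)^\varepsilon\qquad(n\le4),\]
since the analytic conductor satisfies $C(\phi)\ll p^c$. As in Soundararajan's work \cite{So}, we use the Hecke relations at many primes to bound mass in the cusp.

\begin{lemma}\label{high}
Let $\varphi$ be a unit vector in the span of the $\bG(\BQ_p)$-translates of $\phi$, fixed by the principal congruence subgroup of level $p^{2c}$. For each fixed $\gamma>0$ we have $\mu_\varphi\{\lambda\le p^{-\gamma c}\}\to0$.
\end{lemma}
\begin{proof}
Let $U_0$ be the upper triangular unipotent group and $[U_0]=U_0(\BQ)\backslash U_0(\BA)$. Let $\fS$ be the Siegel set of triples $(v,a,\kappa)$, where $v\in[U_0]$, $\kappa\in\bK$, and $a$ is real positive diagonal with all $a_i/a_{i+1}\ge1/2$. Give it the measure $\prod_{i<j}(a_j/a_i)\,dv\,da\,d\kappa$. By reduction theory, the image of this measure under $(v,a,\kappa)\mapsto va\kappa$ is bounded above and below by positive multiples of $dx$. Let $\fS_k(T)$ be the part where $a_k/a_{k+1}\ge T$. Outside the union of these parts we have $\lambda\gg T^{-n^2}$. So it suffices to show that $\int_{\fS_k(T)}|\varphi|^2\to0$ when $T$ is a fixed positive power of $p^c$.

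Put $b=n!$ and let $\ell\le T^{1/b}$. By Lemma \ref{U-op}, \eqref{sym} and the Cayley--Hamilton theorem,
\[\varphi=\sum_{j=1}^b\beta_j\,\CU_k^j\varphi,\qquad\beta_j\ll M_\ell^{nb}.\]
Let $E_{\ell,j}$ be the orthogonal projection on $L^2(\fS)$ which averages $v$ on the right over $U_k(\ell^{-j}\BZ_\ell)$. Since $\varphi$ is spherical at $\ell$, we may take $\kappa_\ell=1$. Multiplying on the left by the rational matrix $z_k^{-j}$ gives
\[(\CU_k^j\varphi)(va\kappa)=\ell^{jk(n-k)/2}(E_{\ell,j}\varphi)(z_k^{-j}vz_k^j,\ z_k^{-j}a,\ \kappa'),\]
where $\kappa'$ is the translate of $\kappa$ by the components of $z_k^{-j}$ away from $\ell$ and $\infty$. The Jacobian of $a\mapsto z_k^{-j}a$ cancels the square of the scalar factor. This substitution divides $a_k/a_{k+1}$ by $\ell^j\le T$, so we remain in $\fS$. Hence
\begin{equation}\label{descend}
\int_{\fS_k(T)}|\varphi|^2\ll M_\ell^{2nb}\int_\fS|E_{\ell,1}\varphi|^2.
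\end{equation}

Write $v=v_1v_2$, with $v_1\in U_k(\BQ)\backslash U_k(\BA)$ and with $v_2$ block diagonal, bounded at $\infty$ and integral elsewhere. Expand $\varphi=\sum_B\varphi_B$ in a Fourier series in $v_1$. The frequencies are matrices $B$ with entries in $p^{-2c}\BZ$, and $B\ne0$ by cuspidality. The projection $E_{\ell,1}$ keeps the $B$ divisible by $\ell$. For a given $B$ there are $\ll c+\|B\|^2$ such primes. The operators $\mathrm{Ad}(v_2a\kappa)^{-1}$ are uniformly bounded on the Lie algebra of $U_k(\BR)$. By Parseval's identity we get
\[\sum_{\ell\ne p}\int_\fS|E_{\ell,1}\varphi|^2\ll c+\sum_Z\|Z\varphi\|^2\ll c,\]
where $Z$ runs over a basis of the real Lie algebra. The last bound follows from the Casimir equation and the bounded archimedean type. Averaging \eqref{descend} over the primes given by \eqref{ramanujan}, we find that its left side is $\ll_\varepsilon p^{\varepsilon c}T^{-1/b}$, which tends to zero for small $\varepsilon$.
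\end{proof}

\subsection{The remaining part}
Recall that $m=\lfloor c/3\rfloor$. Let $Y_m$ be the set of $\bG(\BQ)g\in Y$ such that some $W$ satisfies $d(W,gu(t))<1$ for all $t\in p^{-m}\BZ_p$. It is invariant under $u(p^{-m}\BZ_p)$.

\begin{lemma}\label{bad}
We have $\mu_{\phi^\flat}(Y_m)\to0$.
\end{lemma}
\begin{proof}
Let $g$ and $W$ be as in the definition of $Y_m$, and put $\omega=wg_p$. Write $d(W,g)=r\|\omega\|$. Let $\iota$ be contraction with the first coordinate, so that
\begin{equation}\label{linear}
\omega u(t)=\omega+t\,e_n\wedge\iota\omega.
\end{equation}
Thus $r\|\omega\|<1$ and $r\|e_n\wedge\iota\omega\|<p^{-m}$. The ratio $\|e_n\wedge\omega\|/\|\omega\|$ is the distance from $e_n$ to the subspace defined by $\omega$. If $\iota\omega\ne0$, it defines a smaller subspace. Hence
\[\|e_n\wedge\omega\|\,\|\iota\omega\|\le\|\omega\|\,\|e_n\wedge\iota\omega\|.\]
Put $s=\lfloor m/2\rfloor$. Then $r\|\iota\omega\|\le p^{-s}$ or $r\|e_n\wedge\omega\|\le p^{-s}$. Accordingly, let $a\in\bG(\BQ_p)$ be $\diag(p^{-s},1,\dots,1)$ or $\diag(1,\dots,1,p^s)$. Then $d(W,ga)$ is at most $p^{-sk/n}$ or $p^{-s(n-k)/n}$ respectively. So $\lambda(ga)\le p^{-s/n}$ for one of these two elements $a$. We conclude by applying Lemma \ref{high} to the two vectors $a^{-1}\phi^\flat$.
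\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-split}]
The first assertion follows from Theorem \ref{intro-main} as in the proof of Corollary \ref{intro-div}, with $M_n(\BQ)$ in place of $D$. For the second, \eqref{linear} shows that each $d(W,gu(t))$ is the norm of a vector-valued polynomial in $t$ of degree at most one. So the quantitative non-divergence theorem of Kleinbock and Tomanov \cite{KT} applies. It gives $C,\beta>0$, depending only on $n$ and $p$, such that for $x\notin Y_m$ the proportion of $t\in p^{-m}\BZ_p$ with $\lambda(xu(t))<\varepsilon$ is at most $C\varepsilon^\beta$. By Proposition \ref{lift} and Lemma \ref{bad},
\[\mu_\phi\{\lambda<\varepsilon\}=\mu_{\phi^\flat}\{\lambda<\varepsilon\}\le C\varepsilon^\beta+o(1).\]
Hence every limit is a probability measure.
\end{proof}

\end{document}
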